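\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\newcommand{\EGH}{E_{\mathrm{GH}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\infstar}{inf^{*}}

\title{Metric Scott analysis and Polish group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
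\subjclass[2020]{Primary 03E15, 03C75}
\keywords{continuous logic, Scott analysis, orbit equivalence relations, Gromov--Hausdorff distance, Kadets distance, Banach--Mazur distance}

\begin{document}

\begin{abstract}
We prove that, for every weak modulus, the equivalence relation $E_\infty$ of metric Scott analysis is Borel reducible to the orbit equivalence relation of a Polish group action. More precisely, the back-and-forth pseudo-distance $r_\infty$ is a distance between orbits, and this distance is always attained. It follows that having Gromov--Hausdorff, Kadets, Lipschitz or Banach--Mazur distance $0$ is Borel bireducible with the universal orbit equivalence relation. This answers a question of Ben Yaacov, Doucha, Nies and Tsankov. We also show that the result cannot be strengthened to a classwise Borel isomorphism. In particular, having Gromov--Hausdorff distance $0$ is not itself an orbit equivalence relation.
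\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Classical Scott analysis approximates isomorphism of countable structures, which is the orbit equivalence relation of an action of $S_\infty$. In the metric version, developed by Ben Yaacov, Doucha, Nies and Tsankov \cite{BDNT}, the approximations are pseudo-distances $r_\alpha$ that depend on a \emph{weak modulus} $\Omega$. Their supremum $r_\infty$ defines an equivalence relation $E_\infty$, that of being at distance $0$. If $\Omega$ is universal, then $E_\infty$ is isomorphism, which is reducible to a Polish group action by \cite{EFPRTT}. For other moduli, $E_\infty$ can be strictly coarser, and no group is in sight. The main example is the $1$-Lipschitz modulus on metric spaces, for which $r_\infty$ is the Gromov--Hausdorff distance $\dGH$. We write $\EGH$ for the relation $\dGH=0$.

The Scott sentences of \cite{BDNT} show that every $E_\infty$-class is Borel, as is the case for orbits. Rosendal observed that every orbit equivalence relation is Borel reducible to $\EGH$ \cite[Remark~8.5]{BDNT}. Question~8.6 of \cite{BDNT} asks whether, conversely, $\EGH$ is Borel reducible to an orbit equivalence relation, and the same is asked there for the Kadets distance. Cúth, Doucha and Kurka \cite{CDK1} ruled out the standard obstruction by proving that $E_1$ is not reducible to $\EGH$. In \cite{CDK2}, they showed that the question is the same for most of the usual distances between metric or Banach spaces. Kurka \cite{Kur} then proved that $\dGH$ is universal for a large class of pseudo-distances between orbits, and recorded the question as open.

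Our main theorem gives a positive answer, for all weak moduli at once. We denote by $\cM(L)$ the Polish space of separable $L$-structures.

\begin{theorem}\label{th:main}
There exist a Polish group $G$, a continuous action of $G$ on a compact metrizable space $Y$, and a $G$-invariant, lower semicontinuous distance $\partial\colon Y^2\to[0,\infty]$ with the following property. For every countable signature $L$ and every weak modulus $\Omega$, there is a Borel map $\Phi\colon\cM(L)\to Y$ such that
\[
r_\infty(A,B)=\min_{g\in G}\partial\big(g\Phi(A),\Phi(B)\big)\qquad\text{for all }A,B\in\cM(L).
\]
In particular, $A\mathrel{E_\infty}B$ iff $\Phi(A)$ and $\Phi(B)$ lie in the same orbit. The same holds for $\dGH$ on the space of all Polish metric spaces.
\end{theorem}

The essential point is that the minimum is attained. Orbits are Borel, and $E_1$ is not reducible to an orbit equivalence relation \cite{KL}, so the theorem implies both the Borelness of the $E_\infty$-classes and the non-reducibility of $E_1$ to $\EGH$. It also determines the exact complexity of several classification problems.

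\begin{cor}\label{c:universal}
Each of the following is Borel bireducible with the universal orbit equivalence relation of a Polish group action:
\begin{enumerate}
\item having Gromov--Hausdorff distance $0$, for Polish metric spaces or for those of diameter at most $1$;
\item having Lipschitz distance $0$, for Polish metric spaces;
\item having Kadets distance $0$, for separable, infinite-dimensional Banach spaces;
\item almost isometry (logarithmic Banach--Mazur distance $0$) of separable, infinite-dimensional Banach spaces.
\end{enumerate}
\end{cor}

Thus these relations have the same complexity as isometry of Polish metric spaces \cite{GK} and linear isometry of separable Banach spaces \cite{Mel}.

The next theorem applies to approximate equivalence under an arbitrary Polish group action. To prove it in this generality, we remove a hypothesis from the main theorem of \cite{Kur}, which answers Question~4.1 of that paper.

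\begin{theorem}\label{th:orbit}
Let a Polish group $G$ act continuously on a Polish space $X$, and let $d$ be a $G$-invariant, lower semicontinuous pseudo-distance on $X$. Then the equivalence relation $\inf_{g\in G}d(gx,y)=0$ is Borel reducible to an orbit equivalence relation.
\end{theorem}

After Theorem~\ref{th:main}, one may hope that $\EGH$ is itself induced by a group action, at least up to a Borel change of coding. Our last theorem shows that it is not: no reduction can be inverted in a Borel way.

\begin{theorem}\label{th:no-inverse}
Let $\cM$ be the space of Polish metric spaces of diameter at most $1$. Let a Polish group $G$ act in a Borel way on a standard Borel space $Y$, and let $\Phi\colon\cM\to Y$ be a Borel map that sends every $\EGH$-class into an orbit. Then there is no Borel map $\Psi\colon Y\to\cM$ such that
\begin{equation}\label{eq:inverse}
\dGH\big(\Psi(g\Phi(A)),A\big)=0\qquad\text{for all }A\in\cM,\ g\in G.
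\end{equation}
In particular, $\EGH$ is not classwise Borel isomorphic to an orbit equivalence relation.
\end{theorem}

Here two equivalence relations are \emph{classwise Borel isomorphic} if there are Borel reductions in both directions that induce mutually inverse maps on the quotients. Other analytic equivalence relations with Borel classes that are not classwise Borel isomorphic to an orbit equivalence relation have been studied, following Becker, in \cite{CMR,KLS}, by different methods.

Theorem~\ref{th:main} has a simple discrete prototype: two countable trees are bisimilar iff they become isomorphic when every successor is repeated infinitely often (see Sánchez Terraf \cite{ST}). In the metric setting, one must also add limits of successors. This cannot be done directly, because the limits are taken with respect to $r_\infty$, which is not a Borel function \cite{CDK1}. Instead, we build a single tower of Urysohn-like spaces, independent of the structure, whose points are labelled by monotone connectives. The lattice operations on connectives make the tower homogeneous enough to turn approximate back-and-forth systems into exact automorphisms. Passing to the tower loses information, but it preserves the values of games, and these suffice to recover $r_\infty$.

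Several ingredients are classical. The levels of the tower come from Katětov's construction \cite{Kat}; Urysohn spaces with a Lipschitz map to a fixed space were constructed by Doucha \cite{Dou}. The truncation of connectives is the usual argument for hyperconvexity \cite{AP}. The game is that of Ehrenfeucht and Fraïssé; games of this kind were applied to $\dGH$ in the appendix of \cite{CDK1}.

\section{Labelled trees}\label{sec:trees}

We first put the pseudo-distances of interest into a common form. Let $S=\N^{<\N}$ and $S_k=\N^k$. Put $Q=[0,1]^S$, $Q_k=[0,1]^{S_k}$ and $\cT=Q^\N$, all with the compact product topology. An element $t=(t_j)_{j\in\N}$ of $\cT$ is called a \emph{labelled tree}. Throughout, $\nm{\cdot}$ is the supremum norm, $\vee$ and $\wedge$ denote maximum and minimum, and a product of two metric spaces carries the maximum distance.

\begin{defn}
A \emph{back-and-forth system} is a set $R\subseteq\bigcup_k S_k\times S_k$ that contains $(\emptyset,\emptyset)$ and is such that, for all $(s,s')\in R$,
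\[
\forall i\,\exists i'\ (si,s'i')\in R\qquad\text{and}\qquad\forall i'\,\exists i\ (si,s'i')\in R.
\]
It is an \emph{$\eta$-system} for $t,t'\in\cT$ if $|t_j(s)-t'_j(s')|\le\eta$ for all $j$ and all $(s,s')\in R$. We let $\rho(t,t')\in[0,1]$ be the infimum of the $\eta$ for which an $\eta$-system exists.
\end{defn}

By induction on length, a back-and-forth system relates every $s\in S$ to some $s'$, and vice versa. If we keep only the pairs all of whose initial segments are in $R$, we obtain a back-and-forth system closed under initial segments.

We recall what we need from \cite[Sections~2--4]{BDNT}. An element of $\cM(L)$ is a complete $L$-structure with a dense sequence, indexed by $\N$, in which isolated points occur infinitely often. For $A,B\in\cM(L)$ and $a,b\in\N^n$, one sets
\begin{align*}
r_0(Aa,Bb)&=\sup_\phi|\phi^A(a)-\phi^B(b)|,\\
r_{\alpha+1}(Aa,Bb)&=\sup_{c,e\in\N}\ \inf_{c',e'\in\N}\ r_\alpha(Aac,Bbe')\vee r_\alpha(Aac',Bbe),
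\end{align*}
and one takes suprema at limit ordinals and at $\infty$. Here $\phi$ ranges over the basic $n$-ary $\Omega$-formulas. These form a set that is separable in the uniform norm, and each map $A\mapsto\phi^A(a)$ is Borel. For fixed $A$ and $B$, the sequence $(r_\alpha)$ is non-decreasing and eventually constant. We use nothing else about $\Omega$.

Arbitrary Polish metric spaces are coded by pseudo-distances on $\N$. Recall that $\dGH$ is half the infimum of the distortions of the correspondences between the two dense sets \cite[Theorem~7.3.25]{BBI}.

\begin{prop}\label{p:coding}
For every integer $M\ge1$, there is a Borel map $\cM(L)\to\cT$, $A\mapsto t^{A,M}$, such that
\[
M\rho(t^{A,M},t^{B,M})=r_\infty(A,B)\wedge M.
\]
The same holds for Polish metric spaces and $\dGH$.
\end{prop}

\begin{proof}
For each $n$, let $(\phi_{n,i})_i$ be a uniformly dense sequence of basic $n$-ary $\Omega$-formulas. Enumerate $\N\times\Q$ as $(i_j,q_j)_j$, and for $a\in\N^n$ put
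\[
t^{A,M}_j(a)=0\vee\frac{\phi^A_{n,i_j}(a)-q_j}{M}\wedge1.
\]
Then $M\sup_j|t_j^{A,M}(a)-t_j^{B,M}(b)|=r_0(Aa,Bb)\wedge M$. So for $\eta<M$, an $(\eta/M)$-system is the same thing as a back-and-forth system on which $r_0\le\eta$. On such a system, $r_\alpha\le\eta$ for all $\alpha$ by induction, whence $r_\infty(A,B)\le\eta$. Conversely, if $r_\infty(A,B)<\eta$, then $\{(a,b):r_\infty(Aa,Bb)<\eta\}$ is such a system, because $(r_\alpha)$ stabilizes.

For metric spaces, replace the $\phi_{n,i}$ by the constant $0$ and the functions $\frac12d(a_k,a_l)$, $k,l<n$. A correspondence of distortion at most $2\eta$ gives an $(\eta/M)$-system, consisting of the pairs of tuples that correspond coordinatewise. Conversely, given an $(\eta/M)$-system $R$ with $\eta<M$, build by back-and-forth two surjections $a,b\colon\N\to\N$ with $(a|_n,b|_n)\in R$ for all $n$. Then $\{(a_k,b_k):k\in\N\}$ is a correspondence of distortion at most $2\eta$.
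\end{proof}

\section{A homogeneous tower}\label{sec:tower}

In this section, we construct the group and prove the homogeneity theorem on which the reduction rests.

\subsection{Urysohn spaces over a metric space}

Let $\theta\colon U\to Z$ be a $1$-Lipschitz map. A \emph{prescription} over $F\subseteq U$ is a pair $(\kappa,z)$, with $\kappa\colon F\to[0,\infty)$ and $z\in Z$, such that for all $x,y\in F$,
\[
|\kappa(x)-\kappa(y)|\le d(x,y)\le\kappa(x)+\kappa(y)\qquad\text{and}\qquad d(z,\theta(x))\le\kappa(x).
\]
A point $u\in U$ \emph{realizes} it if $\theta(u)=z$ and $d(u,x)=\kappa(x)$ for all $x\in F$. We say that $\theta$ has the \emph{extension property} if every prescription over a finite set is realized. Taking $F=\emptyset$, we see that such a map is surjective. The following lemma is a variant of the constructions in \cite{Kat,Dou}.

\begin{lemma}\label{l:urysohn}
For every non-empty Polish metric space $Z$, there exist a Polish metric space $U$ and a $1$-Lipschitz map $\theta\colon U\to Z$ with the extension property.
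\end{lemma}

\begin{proof}
A prescription $(\kappa,z)$ over a non-empty finite set $F$ extends to a prescription $(\bar\kappa,z)$ over the whole space, where $\bar\kappa(y)=\min_{x\in F}(\kappa(x)+d(x,y))$.

Start with $U_0=Z$ and $\theta=\mathrm{id}$. Let $U_{n+1}$ be the set of all pairs $(\bar\kappa,z)$ obtained in this way over $U_n$, with the distance $\nm{\bar\kappa-\bar\kappa'}\vee d(z,z')$, and put $\theta(\bar\kappa,z)=z$. This space is separable: approximate $F$ from a countable dense set and the values of $\kappa$ by rationals. Identify $x\in U_n$ with $(d(x,\cdot),\theta(x))$. We have $\nm{\bar\kappa-d(x,\cdot)}=\bar\kappa(x)\ge d(z,\theta(x))$, so the distance from $(\bar\kappa,z)$ to $x$ is $\bar\kappa(x)$. Hence $U_n\subseteq U_{n+1}$ isometrically, and $\theta$ has the extension property on $U_\omega=\bigcup_nU_n$. Let $U$ be the completion of $U_\omega$, and extend $\theta$ by continuity.

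Let $(\kappa,z)$ be a prescription over a non-empty finite set $F\subseteq U$, and let $\eta>0$. Move each point of $F$ into $U_\omega$ by less than $\eta/2$, and realize the restriction of $(\bar\kappa,z)$ to the resulting set. This gives $u$ with $\theta(u)=z$ and $|d(u,x)-\kappa(x)|\le\eta$ for all $x\in F$. Call such a point an $\eta$-realization.

If $\kappa(x)=0$ for some $x$, then $x$ realizes $(\kappa,z)$. Otherwise, put $\eta_n=2^{-n-1}\min\kappa$. If $u_n$ is an $\eta_n$-realization, then $u_n\notin F$, and setting $\kappa(u_n)=\eta_n$ extends the prescription to $F\cup\{u_n\}$. Let $u_{n+1}$ be an $\eta_{n+1}$-realization of this extension. Then $d(u_n,u_{n+1})\le\eta_n+\eta_{n+1}$, and $\lim_nu_n$ realizes $(\kappa,z)$.
\end{proof}

\subsection{The tower}

Let $\cC_k$ be the set of all functions $\phi\colon Q_k\to[0,1]$ that are continuous in the product topology, non-decreasing, and $1$-Lipschitz for $\nm{\cdot}$. We call them \emph{connectives}. The set $\cC_k$ is closed in $C(Q_k)$, so it is a Polish metric space under the uniform distance. A function obtained from connectives by finite maxima, finite minima and addition of constants is again a connective, provided that its values lie in $[0,1]$.

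Define $T_k\colon Q_{k+1}\to Q_k$ by
\[
T_kf(s)=\begin{cases}\sup_if(si)&\text{if $k$ is even,}\\ \inf_if(si)&\text{if $k$ is odd.}\end{cases}
\]
Together these maps define a non-decreasing operator $T\colon Q\to Q$. Define $T_k^m$ in the same way, with $i$ restricted to $i\le m$. If $\phi\in\cC_k$, then $\phi\circ T_k^m\in\cC_{k+1}$, and
\begin{equation}\label{eq:approx}
\phi\circ T_k^m\to\phi\circ T_k\quad\text{pointwise as }m\to\infty.
\end{equation}
The convergence is non-decreasing for even $k$ and non-increasing for odd $k$. For $\phi\in\cC_k$ and $\psi\in\cC_{k+1}$, write
\[
\psi\prec\phi\iff\begin{cases}\psi\le\phi\circ T_k&\text{if $k$ is even,}\\ \psi\ge\phi\circ T_k&\text{if $k$ is odd.}\end{cases}
\]
This relation is closed, and $\phi\circ T_k^m\prec\phi$ for all $m$.

We now define Polish metric spaces $N_k$ and $1$-Lipschitz maps $h_k\colon N_k\to\cC_k$ and $\pi_k\colon N_{k+1}\to N_k$. Let $N_0=\{o\}$ and $h_0(o)(f)=f(\emptyset)$. Given $N_k$ and $h_k$, the set
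\[
Z_k=\{(u,\psi)\in N_k\times\cC_{k+1}:\psi\prec h_k(u)\}
\]
is closed and non-empty. By Lemma~\ref{l:urysohn}, we can choose a Polish metric space $N_{k+1}$ and a $1$-Lipschitz map
\[
(\pi_k,h_{k+1})\colon N_{k+1}\to Z_k
\]
with the extension property. Let $N$ be the disjoint union of the $N_k$.

Let $H$ be the group of all sequences $g=(g_k)$ of surjective isometries $g_k\colon N_k\to N_k$ such that $\pi_kg_{k+1}=g_k\pi_k$. Its elements are \emph{not} required to preserve the maps $h_k$. It is a closed subgroup of $\prod_k\operatorname{Iso}(N_k)$, and hence a Polish group.

Let $\cF$ be the set of all functions $F\colon N\to[0,1]$ that are $1$-Lipschitz on each $N_k$. It is compact and metrizable under pointwise convergence. The action $(gF)(u)=F(g^{-1}u)$ of $H$ on $\cF$ is continuous and preserves $\nm{\cdot}$. For $f\in Q$, define $\hat f\in\cF$ by
\[
\hat f(u)=h_k(u)(f|_{S_k})\qquad(u\in N_k).
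\]
The map $f\mapsto\hat f$ is continuous, and $\hat f(o)=f(\emptyset)$.

For any $F\colon N\to[0,1]$ and $u\in N_k$, let $\hat TF(u)$ be the supremum of $F$ on $\pi_k^{-1}(u)$ if $k$ is even, and the infimum if $k$ is odd. The operator $\hat T$ commutes with the action of $H$, and it is $1$-Lipschitz for $\nm{\cdot}$.

\begin{lemma}\label{l:commute}
For all $f\in Q$, we have $\hat T\hat f=\widehat{Tf}$.
\end{lemma}

\begin{proof}
Let $u\in N_k$ and $\phi=h_k(u)$. As $N_{k+1}\to Z_k$ is onto, $h_{k+1}$ maps $\pi_k^{-1}(u)$ onto $\{\psi:\psi\prec\phi\}$. By \eqref{eq:approx}, the pointwise supremum of this set (for even $k$), or its pointwise infimum (for odd $k$), is $\phi\circ T_k$. Now evaluate at $f|_{S_{k+1}}$.
\end{proof}

\subsection{Homogeneity}

\begin{theorem}\label{th:homog}
For all $t,t'\in\cT$, there exists $g\in H$ such that $\nm{g\hat t_j-\hat t'_j}\le\rho(t,t')$ for all $j$.
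\end{theorem}

Fix $t$ and $t'$. Put $\eps=\rho(t,t')$ and $\eta_n=2^{-n}$, and for each $n$ choose an $(\eps+\eta_n)$-system $R_n$. Let $K_k$ be the set of all $(f,f')\in Q_k\times Q_k$ such that
\[
|f(s)-f'(s')|\le\eps+\eta_n\qquad\text{for all $n$ and all }(s,s')\in R_n\cap(S_k\times S_k).
\]
This set is compact and contains $(t_j|_{S_k},t'_j|_{S_k})$ for every $j$. The back-and-forth property of the $R_n$ gives
\begin{equation}\label{eq:K}
(f,f')\in K_{k+1}\implies(T_kf,T_kf')\in K_k.
\end{equation}
For $\phi,\phi'\in\cC_k$, write $\phi\sim\phi'$ if $|\phi(f)-\phi'(f')|\le\eps$ for all $(f,f')\in K_k$. This is a closed relation.

We will twice truncate a function $\psi$ between two functions $\lambda\le\mu$. The result, $[\psi]_\lambda^\mu=\lambda\vee(\psi\wedge\mu)$, satisfies
\begin{equation}\label{eq:trunc}
\lambda\le[\psi]_\lambda^\mu\le\mu\qquad\text{and}\qquad\psi\wedge\mu\le[\psi]_\lambda^\mu\le\psi\vee\lambda.
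\end{equation}
In particular, if $0\le\psi\le1$, $\lambda\le1$ and $\mu\ge0$, then it takes values in $[0,1]$.

\begin{lemma}\label{l:match}
Let $\phi,\phi'\in\cC_k$ and $\psi\in\cC_{k+1}$ satisfy $\phi\sim\phi'$ and $\psi\prec\phi$. Then there is $\psi^*\prec\phi'$ such that $\psi\sim\psi^*$.
\end{lemma}

\begin{proof}
We treat the case of even $k$. For odd $k$, reverse the order of $[0,1]$ throughout.

First we find, for each $n$, a connective $\xi_n\prec\phi'$ such that
\begin{equation}\label{eq:xi}
|\psi(f)-\xi_n(f')|\le\eps+\eta_n\qquad\text{for all }(f,f')\in K_{k+1}.
\end{equation}
Choose $\sigma\colon S_{k+1}\to S_{k+1}$ with $(s,\sigma(s))\in R_n$ for all $s$, and define a connective $\psi^\sigma$ by $\psi^\sigma(f')=\psi(f'\circ\sigma)$. On $K_{k+1}$ we have $\nm{f-f'\circ\sigma}\le\eps+\eta_n$, so $\psi^\sigma$ satisfies the estimate in \eqref{eq:xi}. By \eqref{eq:K} and the hypotheses,
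\[
\phi'(T_kf')\ge\phi(T_kf)-\eps\ge\psi(f)-\eps\qquad\text{for }(f,f')\in K_{k+1}.
\]
By \eqref{eq:approx}, the relatively open sets
\[
\{(f,f')\in K_{k+1}:\phi'(T_k^mf')>\psi(f)-\eps-\eta_n\}
\]
therefore increase with $m$ and cover $K_{k+1}$. By compactness, one of them is all of $K_{k+1}$. For this $m$, take $\xi_n=\psi^\sigma\wedge(\phi'\circ T_k^m)$.

Next we replace $(\xi_n)$ by a convergent sequence. Put
\[
\chi_0=\xi_0,\qquad\chi_{n+1}=[\xi_{n+1}]_{\chi_n-\eta_n}^{\chi_n+\eta_n}.
\]
By \eqref{eq:trunc} and induction, each $\chi_n$ is a connective, $\chi_n\prec\phi'$, and $\nm{\chi_{n+1}-\chi_n}\le\eta_n$. We claim that \eqref{eq:xi} holds with $\chi_n$ in place of $\xi_n$. Indeed, if it does for $n$, then on $K_{k+1}$,
\[
\chi_n(f')-\eta_n\le\psi(f)+\eps\qquad\text{and}\qquad\chi_n(f')+\eta_n\ge\psi(f)-\eps.
\]
Together with \eqref{eq:trunc} and the estimate for $\xi_{n+1}$, this gives the claim for $n+1$. The uniform limit $\psi^*=\lim_n\chi_n$ is as required.
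\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:homog}]
We construct $g=(g_k)\in H$ by induction on $k$ so that
\begin{equation}\label{eq:ind}
h_k(u)\sim h_k(g_ku)\qquad\text{for all }u\in N_k.
\end{equation}
This suffices: evaluating at $(t_j|_{S_k},t'_j|_{S_k})\in K_k$ gives $|\hat t_j(u)-\hat t'_j(g_ku)|\le\eps$. For $k=0$, \eqref{eq:ind} holds because $(\emptyset,\emptyset)\in R_n$ for all $n$.

Suppose that $g_k$ is given, and write $\pi=\pi_k$ and $h=h_{k+1}$. Call a finite family of pairs $(u_i,u'_i)$ in $N_{k+1}$ \emph{good} if, for all $i$ and $l$,
\[
d(u_i,u_l)=d(u'_i,u'_l),\qquad\pi u'_i=g_k\pi u_i,\qquad h(u_i)\sim h(u'_i).
\]
We show that for every good family and every $u\in N_{k+1}$, there is $u'$ such that the family remains good when $(u,u')$ is added.

Put $\psi=h(u)$, $w=g_k\pi u$ and $\phi'=h_k(w)$. By \eqref{eq:ind} and Lemma~\ref{l:match}, there is $\psi^*\prec\phi'$ with $\psi\sim\psi^*$. If the family is empty, take any $u'$ above $(w,\psi^*)\in Z_k$. Otherwise, put $\kappa_i=d(u,u_i)$, $\psi'_i=h(u'_i)$, and
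\[
\lambda=\max_i(\psi'_i-\kappa_i),\qquad\mu=\min_i(\psi'_i+\kappa_i).
\]
We have $\nm{\psi'_i-\psi'_l}\le d(u'_i,u'_l)\le\kappa_i+\kappa_l$, so $\lambda\le\mu$. Thus $\psi'=[\psi^*]_\lambda^\mu$ is a connective. We check three properties.

First, $\nm{\psi'-\psi'_i}\le\kappa_i$ by \eqref{eq:trunc}, and $d(w,\pi u'_i)=d(\pi u,\pi u_i)\le\kappa_i$.

Second, $\psi'\prec\phi'$. Indeed, the last inequality gives $\nm{\phi'-h_k(\pi u'_i)}\le\kappa_i$. If $k$ is even, then
\[
\psi'_i-\kappa_i\le h_k(\pi u'_i)\circ T_k-\kappa_i\le\phi'\circ T_k
\]
for all $i$, and so $\psi'\le\psi^*\vee\lambda\le\phi'\circ T_k$. If $k$ is odd, we get $\psi'\ge\psi^*\wedge\mu\ge\phi'\circ T_k$ in the same way.

Third, $\psi\sim\psi'$. For $(f,f')\in K_{k+1}$, we have
\[
|\psi'_i(f')-\psi(f)|\le\eps+\nm{h(u_i)-h(u)}\le\eps+\kappa_i.
\]
Hence $\lambda(f')\le\psi(f)+\eps$ and $\mu(f')\ge\psi(f)-\eps$. Now apply \eqref{eq:trunc} and $\psi\sim\psi^*$.

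By the first two properties, the function $u'_i\mapsto\kappa_i$ and the point $(w,\psi')\in Z_k$ form a prescription. Let $u'$ realize it. By the third property, the enlarged family is good.

Exchanging the roles of $t$ and $t'$ and replacing $g_k$ by $g_k^{-1}$, we can also prescribe $u'$ and find $u$. A back-and-forth construction now produces an isometry between two dense subsets of $N_{k+1}$, every finite part of which is good. It extends to a surjective isometry $g_{k+1}$ of $N_{k+1}$. The conditions $\pi g_{k+1}u=g_k\pi u$ and $h(u)\sim h(g_{k+1}u)$ are closed, so they hold for all $u$.
\end{proof}

\section{The reduction}\label{sec:reduction}

Theorem~\ref{th:homog} is one half of the reduction. To obtain a converse, we apply it not to $t$ itself but to the games that compare $t$ with all other labelled trees.

We read $s=(m_0,n_0,m_1,n_1,\dots)\in S$ as a position in a game in which two sequences $a$ and $b$ are built. In round $i$, Player~I plays $m_i$ and Player~II replies with $n_i$. If $m_i=2c$, then $a_i=c$ and $b_i=n_i$. If $m_i=2c+1$, then $b_i=c$ and $a_i=n_i$. Let $a(s)$ and $b(s)$ be the finite sequences determined by $s$. Both have length at least $\lfloor|s|/2\rfloor$.

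For $t,p\in\cT$, define $\ell^{t,p}\in Q$ by
\[
\ell^{t,p}(s)=\max\big\{|t_j(a(s)|_i)-p_j(b(s)|_i)|:i,j\le|s|/2\big\}.
\]
The map $(t,p)\mapsto\ell^{t,p}$ is continuous. As $\ell^{t,p}(s)$ does not decrease when $s$ is extended, we have $\ell^{t,p}\le T\ell^{t,p}$. Fix a dense sequence $(p^n)$ in $\cT$, and define continuous maps $\Gamma\colon\cT\to\cT$ and $\Theta\colon\cT\to\cF^\N$ by
\[
\Gamma(t)=\big(\ell^{t,p^n}\big)_n,\qquad\Theta(t)=\big(\widehat{\ell^{t,p^n}}\big)_n.
\]
The group $H$ acts diagonally on $\cF^\N$.

\begin{lemma}\label{l:upper}
For all $t,t'\in\cT$, we have $\rho(\Gamma(t),\Gamma(t'))\le\rho(t,t')$.
\end{lemma}

\begin{proof}
Let $R$ be an $\eta$-system for $t,t'$ that is closed under initial segments. Let $\tilde R$ consist of the pairs $(s,s')$ of positions of equal length such that the corresponding moves of Player~I have the same parity, $b(s)=b(s')$, and $(a(s),a(s'))\in R$. Given such a pair, a further move in one of the two positions extends either $b$ or $a$. In the first case, copy it in the other position; in the second, match it using $R$. Thus $\tilde R$ is a back-and-forth system. For $(s,s')\in\tilde R$ and any $p$, the definition of $\ell$ gives $|\ell^{t,p}(s)-\ell^{t',p}(s')|\le\eta$.
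\end{proof}

\begin{lemma}\label{l:lower}
For all $t,t'\in\cT$ and $g\in H$, we have $\rho(t,t')\le\nm{g\Theta(t)-\Theta(t')}$.
\end{lemma}

\begin{proof}
Let $\eps$ be the right-hand side, and put $v_0=\ell^{t,t}$ and $w_0=\ell^{t',t}$. Taking a subsequence of $(p^n)$ that converges to $t$, we obtain $\nm{g\hat v_0-\hat w_0}\le\eps$.

Define $v_{\alpha+1}=Tv_\alpha$, taking suprema at limit ordinals, and define $w_\alpha$ in the same way. Since $v_0\le Tv_0$ and $T$ is non-decreasing, the sequence $(v_\alpha)$ is non-decreasing. It therefore stabilizes at some $v_\infty=Tv_\infty$. Likewise, $(w_\alpha)$ stabilizes at some $w_\infty=Tw_\infty\ge w_0$. We have
\[
\nm{g\hat v_\alpha-\hat w_\alpha}\le\eps\qquad\text{for all }\alpha,
\]
by induction. At successor steps, use Lemma~\ref{l:commute} and the fact that $\hat T$ is $1$-Lipschitz and commutes with $g$. At limit steps, the suprema are limits in $Q$, and $f\mapsto\hat f$ is continuous. Evaluating at $o$, which is fixed by $g$, we get
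\[
|v_\infty(\emptyset)-w_\infty(\emptyset)|\le\eps.
\]

Let $D$ be the set of positions in which $a_i=b_i$ in every completed round. Then $v_0=0$ on $D$. All immediate extensions of a position of even length in $D$ are in $D$, and a position of odd length in $D$ has an immediate extension in $D$. By induction, $v_\alpha=0$ on $D$ for all $\alpha$. Hence $v_\infty(\emptyset)=0$ and $w_\infty(\emptyset)\le\eps$.

Fix $\eta>\eps$, and let $W$ be the set of positions $s$ of even length with $w_\infty(s)<\eta$. Then $\emptyset\in W$. Since $w_\infty(s)=\sup_m\inf_nw_\infty(smn)$, for every $s\in W$ and every $m$ there is $n$ with $smn\in W$. It follows that $\{(a(s),b(s)):s\in W\}$ is a back-and-forth system. Given $s\in W$ and $j\in\N$, extend $s$ to some $s^*\in W$ with $|s^*|\ge2j$. Then
\[
|t'_j(a(s))-t_j(b(s))|\le w_0(s^*)\le w_\infty(s^*)<\eta.
\]
So we have an $\eta$-system for $t',t$, and $\rho(t,t')\le\eta$.
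\end{proof}

\begin{theorem}\label{th:trees}
For all $t,t'\in\cT$,
\[
\rho(t,t')=\min_{g\in H}\nm{g\Theta(t)-\Theta(t')}.
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:homog} to $\Gamma(t)$ and $\Gamma(t')$. By Lemma~\ref{l:upper}, this gives $g\in H$ with $\nm{g\Theta(t)-\Theta(t')}\le\rho(t,t')$. By Lemma~\ref{l:lower}, no element of $H$ does better.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $G=\prod_{M\ge1}H$ act coordinatewise on $Y=\prod_{M\ge1}\cF^\N$, and put
\[
\partial(y,y')=\sup_MM\nm{y_M-y'_M},\qquad\Phi(A)=\big(\Theta(t^{A,M})\big)_{M\ge1}.
\]
The distance $\partial$ is invariant and lower semicontinuous, and $\Phi$ is Borel. By Theorem~\ref{th:trees} and Proposition~\ref{p:coding}, the least possible value of the $M$-th term in $\partial(g\Phi(A),\Phi(B))$ is $r_\infty(A,B)\wedge M$. The coordinates of $g$ can be chosen independently, so all these values are attained simultaneously. Their supremum is $r_\infty(A,B)$. The proof for $\dGH$ is identical.
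\end{proof}

\section{Applications}

\subsection{Distances between metric and Banach spaces}

\begin{proof}[Proof of Corollary~\ref{c:universal}]
By \cite[Theorem~1]{CDK2}, all the relations in the statement are Borel bireducible with $\EGH$. Every orbit equivalence relation is Borel reducible to $\EGH$ (see \cite[Remark~8.5]{BDNT} or \cite[Corollary~1.2]{Kur}). The converse reduction is given by Theorem~\ref{th:main}.
\end{proof}

\subsection{Distances between orbits}

Let $G$, $X$ and $d$ be as in Theorem~\ref{th:orbit}, and write $d_G(x,y)=\inf_gd(gx,y)$. Kurka \cite[Theorems~1.1 and~3.1]{Kur} proved that if $d$ is a supremum of continuous pseudo-distances, then there is a Borel assignment $x\mapsto A_x$ of Polish metric spaces such that
\begin{equation}\label{eq:kurka}
\dGH(A_x,A_y)\le d_G(x,y)\wedge1\le2\,\dGH(A_x,A_y).
\end{equation}
He asked whether the additional hypothesis on $d$ can be dropped. We show that it can, using Vaught transforms \cite{Vau} in the real-valued form of \cite[Section~6]{BDNT}. Together with Theorem~\ref{th:main}, this proves Theorem~\ref{th:orbit}.

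\begin{prop}\label{p:kurka}
A Borel assignment satisfying \eqref{eq:kurka} exists for every $G$-invariant, lower semicontinuous pseudo-distance $d$.
\end{prop}

\begin{proof}
We may assume that $d\le1$. Let $U,V\subseteq X$ be non-empty open sets and let $\delta>0$ be such that $d\ge\delta$ on $U\times V$. We first construct a Borel function $\phi\colon X\to[0,1]$ that is $1$-Lipschitz for $d$, vanishes on $U$, and is at least $\delta$ on $V$.

Put $u(x)=d(x,U)$ and $l_0(x)=0\vee(\delta-d(x,V))$. Both functions are $1$-Lipschitz, $l_0\le u$, and the sets $\{u<q\}$ and $\{l_0>q\}$ are analytic for all $q$. Suppose that $0\le l_n\le u$ and that all the sets $\{l_n>q\}$ are analytic. By Lusin's separation theorem, for each $q\in\Q$ there is a Borel set $B_q\supseteq\{l_n>q\}$ disjoint from $\{u<q\}$. Put
\[
b_n(x)=0\vee\sup\{q:x\in B_q\},\qquad l_{n+1}(x)=\sup_y\big(b_n(y)-d(x,y)\big).
\]
Then $b_n$ is Borel, $l_{n+1}$ is $1$-Lipschitz, the sets $\{l_{n+1}>q\}$ are analytic, and $l_n\le b_n\le l_{n+1}\le u$. The function $\phi=\sup_nb_n=\sup_nl_n$ is as required.

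Let $\gamma$ be a compatible, right-invariant distance on $G$. For $F\colon G\to\mathbb R$, let $\infstar_gF(g)$ be the infimum of the $q$ such that $\{F<q\}$ is non-meagre. For $m\ge1$, define $\phi^m\colon X\to[0,1]$ by
\[
\phi^m(x)=\infstar_{g\in G}\big(\phi(gx)+m\gamma(g,1)\big).
\]
This function is Borel by \cite[16.1]{Kec}, and it is $1$-Lipschitz because $d$ is invariant. We have $\phi^m(hx)=\infstar_g(\phi(gx)+m\gamma(g,h))$, so $h\mapsto\phi^m(hx)$ is $m$-Lipschitz for $\gamma$. By continuity of the action, $\phi^m=0$ on $U$, and for each $y\in V$, we have $\phi^m(y)\ge\delta$ for all large $m$.

Now let $U$ and $V$ range over a countable basis, $\delta$ over the rationals, and $m$ over the positive integers. Enumerate the resulting functions $\phi^m$ as $(\psi_i)$, with corresponding constants $m_i$. (If there are none, then $d=0$ and there is nothing to prove.) Lower semicontinuity of $d$ gives
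\[
d(x,y)=\sup_i|\psi_i(x)-\psi_i(y)|.
\]
Let $X'$ be the space of all sequences $(F_i)$ of $m_i$-Lipschitz functions $G\to[0,1]$. It is compact and metrizable under pointwise convergence, and $G$ acts on it continuously by $(hF_i)(g)=F_i(gh)$. The uniform distance $d'$ on $X'$ is invariant and is a supremum of continuous pseudo-distances. The map $X\to X'$, $x\mapsto(g\mapsto\psi_i(gx))_i$, is Borel, equivariant, and isometric from $d$ to $d'$. Hence it is also isometric from $d_G$ to $d'_G$. It remains to apply Kurka's theorem to $(X',d')$.
\end{proof}

\begin{remark}
In Theorem~\ref{th:orbit}, ``lower semicontinuous'' cannot be weakened to ``Borel''. Take the trivial group and the $\{0,1\}$-valued pseudo-distance whose zero set is $E_1$, and apply \cite{KL}.
\end{remark}

\section{Reductions have no Borel inverse}

In this section, we prove Theorem~\ref{th:no-inverse}. We will construct an $\EGH$-class every member of which has a distance that codes a separation of two inseparable $\Pi^1_1$ sets. A Borel inverse would allow us to make this separation effective.

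We use the following standard facts. The first two concern countable graphs; see \cite{FS} and \cite[Chapter~13]{Gao}. For the third, see \cite{Mos} and \cite{Gao}.
\begin{itemize}
\item There is a Borel map assigning to each tree $\tau$ on $\N$ two graphs $U^0_\tau$ and $U^1_\tau$ that are isomorphic iff $\tau$ is ill-founded.
\item Isomorphism of connected graphs on $\N$ is Borel complete. So there is a Borel map from sequences of graphs to connected graphs on $\N$ under which two sequences have isomorphic images iff they are termwise isomorphic.
\item For every $z\in2^\N$, any two disjoint $\Sigma^1_1(z)$ subsets of $\N$ are separated by a $\Delta^1_1(z)$ set, whereas some pair of disjoint $\Pi^1_1(z)$ subsets of $\N$ is not. The Gandy--Harrington topology on $2^\N$, with basis the $\Sigma^1_1(z)$ sets, is strong Choquet, so its square is a Baire space.
\end{itemize}

Let $\bar\tau=(\tau_k)$ be a sequence of trees. For $y\in2^\N$, let $\Lambda(y)$ be the connected graph associated with the sequence $(U^{y(k)}_{\tau_k})_k$. Then
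\begin{equation}\label{eq:graphs}
\Lambda(y)\cong\Lambda(y')\iff y(k)=y'(k)\text{ for all $k$ such that $\tau_k$ is well-founded.}
\end{equation}
Put $e(y)=\frac12+\sum_ky(k)4^{-k-2}$. This is a continuous injection of $2^\N$ into $[\frac12,\frac34]$.

For $x\in2^\N$, define a metric space $A(\bar\tau,x)$ as follows. Its underlying set is the disjoint union of the graphs $\Lambda(y)$, where $y$ ranges over the sequences that differ from $x$ in finitely many places. Adjacent vertices of $\Lambda(y)$ are at distance $e(y)$, and all other pairs of distinct points are at distance $1$. Listing every point infinitely often in a fixed way, we obtain a Borel map $(\bar\tau,x)\mapsto A(\bar\tau,x)\in\cM$.

\begin{lemma}\label{l:class}
Let $P=\{k:\tau_k\text{ is well-founded}\}$, let $x\in2^\N$, and let $F=\{y\in2^\N:y|_P=x|_P\}$.
\begin{enumerate}
\item If $x'\in F$, then $\dGH(A(\bar\tau,x),A(\bar\tau,x'))=0$.
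\item If $C\in\cM$ and $\dGH(C,A(\bar\tau,x))=0$, then $d^C(n)\in e(F)$ for some $n\in\N^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $m$, let $w\in2^\N$ be equal to $0$ below $m$ and to $x+x'$ from $m$ on, with addition modulo $2$. The map $y\mapsto y+w$ is a bijection from the finite modifications of $x$ onto those of $x'$. Since $w$ vanishes on $P$, \eqref{eq:graphs} gives $\Lambda(y)\cong\Lambda(y+w)$. Moreover, $|e(y)-e(y+w)|\le4^{-m}$. So there is a bijection of distortion at most $4^{-m}$ between the two spaces.

(2) All distances in $C$ lie in the closed set $\{0\}\cup[\frac12,\frac34]\cup\{1\}$. In particular, $C$ is discrete, so each of its points occurs in the distinguished sequence. Call two points adjacent if their distance is in $[\frac12,\frac34]$. Every correspondence of distortion less than $\frac14$ between $C$ and $A(\bar\tau,x)$ is then a graph isomorphism. Hence $C$ has a connected component isomorphic to $\Lambda(x)$. Let $n$ be an edge of this component.

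For $\eta<\frac14$, a correspondence of distortion less than $\eta$ takes this component onto some $\Lambda(y)\cong\Lambda(x)$. Then $y\in F$ by \eqref{eq:graphs}, and $|d^C(n)-e(y)|<\eta$. As $e(F)$ is compact, $d^C(n)\in e(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:no-inverse}]
Suppose that $\Psi$ satisfies \eqref{eq:inverse}. Let $\cV$ be a countable basis of non-empty open subsets of $G$. For $k\in\N$ and $i\in\{0,1\}$, put $I_{k,i}=\{e(y):y(k)=i\}$. For $A\in\cM$, $n\in\N^2$ and $V\in\cV$, define
\[
D_i(A,n,V)=\big\{k\in\N:d^{\Psi(g\Phi(A))}(n)\in I_{k,i}\text{ for comeagre many }g\in V\big\}.
\]
The sets $D_0(A,n,V)$ and $D_1(A,n,V)$ are disjoint. By \cite[16.1]{Kec}, the relation
\[
k\in D_i(A(\bar\tau,x),n,V)
\]
is Borel in $(\bar\tau,x,n,V,i,k)$. Fix $z\in2^\N$ such that it is $\Delta^1_1(z)$.

Let $P_0,P_1\subseteq\N$ be disjoint $\Pi^1_1(z)$ sets that no $\Delta^1_1(z)$ set separates. Choose a $z$-recursive sequence $\bar\tau$ such that $\tau_k$ is well-founded iff $k\in P_0\cup P_1$, and write $A_x=A(\bar\tau,x)$. The set
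\[
F=\{x\in2^\N:k\notin P_{1-x(k)}\text{ for all }k\}
\]
is non-empty and $\Sigma^1_1(z)$. It consists of the $x$ that are equal to $0$ on $P_0$ and to $1$ on $P_1$, so Lemma~\ref{l:class} applies to $F$ and any of its elements.

We claim that for all $x,x'\in F$, there are $n\in\N^2$ and $V,V'\in\cV$ such that
\begin{equation}\label{eq:sep}
\begin{gathered}
P_0\subseteq D_0(A_x,n,V),\qquad P_1\subseteq D_1(A_{x'},n,V'),\\
D_0(A_x,n,V)\cap D_1(A_{x'},n,V')=\emptyset.
\end{gathered}
\end{equation}
By \eqref{eq:inverse} and Lemma~\ref{l:class}(2), the Borel sets $\{g:d^{\Psi(g\Phi(A_x))}(n)\in e(F)\}$, for $n\in\N^2$, cover $G$. So one of them is comeagre in some $V\in\cV$. For these $n$ and $V$, we have $P_i\subseteq D_i(A_x,n,V)$ for $i=0,1$. By Lemma~\ref{l:class}(1), $\Phi(A_{x'})=h\Phi(A_x)$ for some $h\in G$. Choose $V'\in\cV$ with $V'h\subseteq V$. Then
\[
D_i(A_x,n,V)\subseteq D_i(A_{x'},n,V')\qquad\text{for }i=0,1.
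\]
The two sets on the right are disjoint, and \eqref{eq:sep} follows.

Give $F$ the Gandy--Harrington topology relative to $z$, so that $F\times F$ is a Baire space. Each set $\{x:k\in D_i(A_x,n,V)\}$ is $\Delta^1_1(z)$ and hence clopen. Therefore, for fixed $n,V,V'$, the pairs $(x,x')$ that satisfy \eqref{eq:sep} form a closed subset of $F\times F$. By the claim, these countably many closed sets cover $F\times F$. So one of them contains a product $O\times O'$ of non-empty $\Sigma^1_1(z)$ sets. For the corresponding $n,V,V'$, the sets
\[
\bigcup_{x\in O}D_0(A_x,n,V)\qquad\text{and}\qquad\bigcup_{x'\in O'}D_1(A_{x'},n,V')
\]
are disjoint, are $\Sigma^1_1(z)$, and contain $P_0$ and $P_1$, respectively. A $\Delta^1_1(z)$ set that separates them also separates $P_0$ from $P_1$, which is a contradiction.

Finally, a classwise Borel isomorphism between $\EGH$ and an orbit equivalence relation would provide maps $\Phi$ and $\Psi$ satisfying \eqref{eq:inverse}.
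\end{proof}

\end{document}
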